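# The Weyl chamber length boundary of the $G_2'$-Hitchin component

Claude

*Autonomous unpublished manuscript*

**Abstract.** Evans, Ouyang and Tamburelli determined the limits of the induced metrics on the almost-complex curves of $G_2'$-Hitchin representations. We determine the limits of the eigenvalues of the representations themselves, along arbitrary divergent sequences. Parreau's boundary of the Hitchin components of $G_2'$ and $\mathrm{SO}_0(2,3)$ consists exactly of the length functions of Weyl-chamber-valued mixed structures. We also compute the eigenvalue asymptotics along rays of cyclic Higgs bundles for every split simple group of rank at least two.

## 1. Introduction

Let $S$ be a closed oriented surface of genus at least two and let $\Gamma=\pi_1S$. Let $G$ be a connected adjoint split real simple group of rank $r\ge2$ and Coxeter number $h$. Write $\lambda:G\to\mathfrak a^+$ for the Jordan projection to the closed Weyl chamber.

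A marked Riemann surface $X$ and a differential $q\in H^0(X,K^h)$ define a cyclic Higgs bundle in the Hitchin section, and hence a Hitchin representation $\rho(X,q)$. In rank two, every Hitchin representation comes from a unique pair $(X,q)$ [Lab].

Parreau [Par] compactified the Hitchin component by Jordan projections. Her boundary $\partial\mathrm{Hit}(S,G)$ is the set of projective classes of nonzero pointwise limits
$$\lim t_n\,\lambda\circ\rho_n:\Gamma\to\mathfrak a^+,\qquad t_n\to0^+.$$

### Previous results

* For $G_2'$, Evans–Ouyang–Tamburelli [EOT] proved that the projective limits of the induced metrics are exactly the sextic mixed structures. The analogues for $\mathrm{SL}_3\mathbb R$ and $\mathrm{SO}_0(2,3)$ are in [OT1, OT2]. These theorems do not compute eigenvalues, and they do not distinguish $q$ from $e^{i\theta}q$.
* For $\mathrm{PSL}_2\mathbb R\times\mathrm{PSL}_2\mathbb R$, the boundary is described by vector-valued mixed structures [BIPP, MOT]. For $\mathrm{SL}_3\mathbb R$, a description by mixed structures was announced by Cooper, Delp, Long and Thistlethwaite; see [Wie].
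* The limit of $\lambda\circ\rho(X,sq)$ along a ray was found for $\mathrm{SL}_3\mathbb R$ by Loftin–Tamburelli–Wolf [LTW]. Reid [Rei] extended it to sequences asymptotic to rays. Ma [Ma] treated rays for $\mathrm{PSp}_4\mathbb R\cong\mathrm{SO}_0(2,3)$, and left $G_2'$ and general $\mathrm{SL}_n\mathbb R$ open.

### Definitions

Where $q=dz^h$, the Higgs field is conjugate to $\Lambda\,dz$ for a fixed regular element $\Lambda\in\mathfrak a\otimes\mathbb C$ (see §3). Put $H(w)=2\operatorname{Re}(w\Lambda)$, and let $\mathbf v(w)\in\mathfrak a^+$ be the Weyl conjugate of $H(w)$. It depends only on $w^h$, because $e^{2\pi i/h}\Lambda$ is Weyl conjugate to $\Lambda$ [Kos].

For $G_2'\subset \mathrm{SL}_7\mathbb R$ ($h=6$) and $\mathrm{SO}_0(2,3)\subset\mathrm{SL}_5\mathbb R$ ($h=4$), we normalize $q$ so that the Higgs field has characteristic polynomial $x(x^h-q)$. Then $\mathbf v(w)$ is the decreasing rearrangement of $0$ and the numbers $2\operatorname{Re}(\zeta w)$ with $\zeta^h=1$. In these two cases $\mathbf v:\mathbb C\to\mathfrak a^+$ is onto.

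A *flat piece* $(Y,q)$ consists of:

* a union $Y$ of components of the complement of a multicurve, where $Y=S$ and $Y=\emptyset$ are allowed;
* a complex structure of finite type on $Y$;
* a holomorphic $h$-differential $q$, nonzero on each component, for which the metric $|q|^{2/h}$ has finite area.

The *singular points* are the zeros and the punctures. We write $Y^*$ for $Y$ minus the zeros.

The completed universal cover $\hat Y$ of a component is CAT(0). Its added points correspond to the boundary lines of the lift $\tilde Y\subset\tilde S$.

Each $\gamma\in\Gamma$ has a *flat representative*, as in [DLR]. If $\gamma$ lies in $Y$, this is its closed geodesic, which is a point when $\gamma$ is peripheral. Otherwise, put $\gamma$ in minimal position with $\partial Y$. Each arc of $\gamma\cap Y$ then determines two added points of $\hat Y$, and we take the geodesic between them.

The flat representative is a finite union of straight segments $e$. Put $w_e=\int_eq^{1/h}$ and
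$$L_q(\gamma)=\sum_e\mathbf v(w_e),\qquad \ell_q(\gamma)=\sum_e|w_e|.$$

We say that $(X_n,q_n)$ *converges to $q$ on $Y$* if, after isotopies, the complex structures and the differentials converge smoothly on compact subsets of $Y$.

Now let $G=G_2'$ or $\mathrm{SO}_0(2,3)$. Let $\varpi_1,\varpi_2\in\mathfrak a^+$ be the basis dual to the simple roots $\alpha_1,\alpha_2$. An *$\mathfrak a^+$-mixed structure* is a flat piece $(Y,q)$ together with measured laminations $\eta_1,\eta_2$ in $S\setminus Y$ such that $i(\eta_1,\eta_2)=0$. Curves of $\partial Y$ may be leaves. Its length function is
$$L_{q,\eta}(\gamma)=L_q(\gamma)+i(\eta_1,\gamma)\varpi_1+i(\eta_2,\gamma)\varpi_2 .$$

For these two groups, let $g_\nu$ be the induced metric of the equivariant almost-complex curve in $\mathbb S^{2,4}$, respectively the maximal surface in $\mathbb H^{2,2}$. We normalize it as $m=\frac12g_\nu$.

### New results

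**Theorem A.** *Let $G=G_2'$ or $\mathrm{SO}_0(2,3)$.*

1. *The boundary $\partial\mathrm{Hit}(S,G)$ is exactly the set of projective classes of nonzero functions $L_{q,\eta}$. The endpoints of rays $s\mapsto\rho(X,sq)$ are dense in it.*
2. *Suppose $t_n\to0$ and $t_n\lambda\circ\rho(X_n,q_n)\to L$. Along a subsequence, $(X_n,t_n^hq_n)$ converges on some $Y$ to a flat piece $q$, the total flat areas converge to the area of $q$, and $L=L_{q,\eta}$ for some $\eta_1,\eta_2$. Moreover*
$$t_n\ell_{m_n}\to\ell_q+i(\eta_0,\cdot)$$
*for a measured lamination $\eta_0$ in $S\setminus Y$ that crosses neither $\eta_1$ nor $\eta_2$.*

**Theorem B.** *Let $G$ be any split simple group as above. Suppose $t_n\to0$ and $(X_n,t_n^hq_n)$ converges on $Y$ to a flat piece $q$. Then, for every closed curve $\gamma$ in $Y$,*
$$t_n\,\lambda\big(\rho(X_n,q_n)(\gamma)\big)\longrightarrow L_q(\gamma).$$
*In particular, for $X$ closed and $q\ne0$, we have $s^{-1/h}\lambda\circ\rho(X,sq)\to L_q$ on all of $\Gamma$ as $s\to\infty$.*

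The main theorem of [EOT] is recovered in §7. The circle $\{e^{i\theta}q\}$, which gives one boundary point in [EOT], gives a circle of distinct boundary points here. We identify the boundary as a set of length functions and do not determine its homeomorphism type. Theorem A does not cover $\mathrm{SL}_3\mathbb R$.

The proof of Theorem B needs no Stokes matrices and no analysis at zeros or punctures. Instead, positivity traps the attracting flag of $\gamma$ between those of two nonsingular closed geodesics.

## 2. Two lemmas on flat pieces

For a norm $N$ on $\mathbb C$ invariant under the $h$-th roots of unity, put $\ell^N_q(\gamma)=\sum_eN(w_e)$. The first lemma is standard; compare [Rei, PS].

**Lemma 1.** *Geodesics in $\hat Y$ minimize $N$-length. Hence their $N$-lengths define a metric $d_N$, and closed geodesics minimize $N$-length in their homotopy classes.*

*Proof.* Every planar norm has the form $N(w)=\int|\operatorname{Im}(e^{-i\theta}w)|\,d\kappa(\theta)$ for a positive measure $\kappa$. We may take $\kappa$ invariant under rotation by $2\pi/h$. In each direction, only countably many trajectories hit a singular point. So the $N$-length of a path is the integral of its number of crossings with complete nonsingular lines, against a measure on these lines.

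Each such line separates $\hat Y$. A geodesic crosses it at most once, and in that case every path with the same endpoints meets it. For closed curves, apply this to large powers. ∎

**Lemma 2.** *Let $m_n$ be possibly singular metrics on $S$ converging to $|q|^{2/h}$ locally uniformly on $Y^*$. Given $\gamma\in\Gamma$ and $\varepsilon>0$, there is a compact $K\subset Y^*$ such that, for large $n$, every loop homotopic to $\gamma$ has $m_n$-length at least $\ell_q(\gamma)-\varepsilon$ inside $K$.*

*Proof.* Collapse the $\delta$-neighbourhood of each singular point radially, stretching a fixed larger cone neighbourhood. This map is $(1+O(\delta))$-Lipschitz. Let $K$ be the complement in $Y$ of the open $\delta$-neighbourhoods.

For each lift $\tilde Y$, the collapse extends to a map $\tilde S\to\hat Y$ sending each complementary half-plane to the corresponding added point. If $\gamma$ crosses $\tilde Y$, the lifted loop maps to a path joining the two relevant added points. If $\gamma$ preserves $\tilde Y$, it maps to a $\gamma$-invariant path. Sum over these lifts modulo $\langle\gamma\rangle$. The $q$-length of the loop inside $K$ is thus at least $\ell_q(\gamma)/(1+O(\delta))$. Uniform convergence on $K$ finishes the proof. ∎

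## 3. The Toda equations

We recall the form of Hitchin's equations from [Bar]. Let $\beta_0,\dots,\beta_r$ be the highest root and the negatives of the simple roots, for the Cartan subalgebra used to define the Hitchin section. Up to scale, their only linear relation is $\sum n_i\beta_i=0$, where $n_0=1$ and $\sum n_i=h$. Let $e_i$ be unit root vectors, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition.

A local coordinate $z$ determines a lift $F$ to $G$ of the equivariant harmonic map. The lift depends only on $dz$, is natural under deck transformations, and satisfies
$$F^{-1}dF=A+\phi\,dz+\phi^*d\bar z,\qquad \phi=\sum\phi_ie_i,\qquad|\phi_i|^2=n_iU_i. \tag{1}$$
Here $\phi_i>0$ for $i\geq1$, and $\phi_0$ has the argument of $q$. The form $A$ is the $\mathfrak k$-part, and it is linear in the first derivatives of $\log U_1,\dots,\log U_r$.

The tensors $U_i|dz|^2$ are globally defined. For a suitable multiple of the Killing form,
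$$\prod U_i^{n_i}=|q|^2,\qquad \partial_z\partial_{\bar z}\log U_i=\Big(\beta_i,\sum_jn_jU_j\beta_j\Big)\quad\text{where }U_i>0. \tag{2}$$

The element $\Lambda=\sum\sqrt{n_i}\,e_i$ is regular semisimple [Kos] and commutes with $\Lambda^*$. We choose $\mathfrak a\subset\mathfrak p$ to contain all $H(w)=w\Lambda+\bar w\Lambda^*$. No root vanishes on $\Lambda$, so $H(w)$ is regular for all but finitely many directions $w$.

Put $g=\frac1h\sum n_iU_i$, regarded as a conformal metric. Part (c) below is a weak form of the decoupling estimates of [CL, Moc].

**Lemma 3.** *There is a constant $C=C(G)$ for which the following hold.*

*(a) $g\ge|q|^{2/h}$, and $\operatorname{Area}(g)-\operatorname{Area}(|q|^{2/h})\le C\sqrt{|\chi(S)|\operatorname{Area}(g)}$.*

*(b) $C^{-1}U_i\le g\le CU_i$ for $i\ge1$.*

*(c) Under the hypotheses of Theorem B, let $F_n$ be the lifts given by natural coordinates of $q_n$, with convergent choices of roots. Then, locally uniformly on $Y^*$,*
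$$t_n^2U_{i,n}\to|q|^{2/h},\qquad t_nF_n^{-1}dF_n\to H(q^{1/h}).$$

*Proof.* The inequality $g\ge|q|^{2/h}\geq\min U_i$ follows from (2) and the arithmetic–geometric mean inequality. Convexity of $\log\sum n_ie^{x_i}$ and (2) give
$$\partial_z\partial_{\bar z}\log g\ \ge\ \frac{|\sum n_iU_i\beta_i|^2}{hg}\ \ge\ \frac{(\max U_i-\min U_i)^2}{Cg}. \tag{3}$$
The last step holds because $\sum n_iU_i\beta_i$ vanishes only when all the $U_i$ are equal.

(a) By (3) and Gauss–Bonnet, $\int(g-|q|^{2/h})^2/g\le C|\chi(S)|$. Apply Cauchy–Schwarz.

(b) The first inequality is clear. Since $(\beta_i,\beta_j)\le0$ for $i\ne j$, we have $\partial_z\partial_{\bar z}\log U_i\le CU_i$. At a maximum of $g/U_i$, (3) therefore gives $(g-U_i)^2\le CgU_i$. This bounds $g/U_i$.

(c) Suppose $q=dz^h$ on $\{|z|<R\}$. Then $g\geq1$, and (3) gives $\partial_z\partial_{\bar z}(g-1)\ge C^{-1}(g-1)^2$. Comparison with a supersolution gives
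$$g-1\le 6CR^2(R^2-|z|^2)^{-2}.$$
As $R\to\infty$, we get $g\to1$ on bounded discs. Since $\prod U_i^{n_i}=1$, this forces $U_i\to1$. Interior gradient estimates for (2) then give $d\log U_i\to0$.

Finally, the points of a compact subset of $Y^*$ are centres of flat $q_n$-discs whose radii tend uniformly to infinity. Apply (1). ∎

## 4. Proof of Theorem B

Identify the full flag manifold with the set of closed Weyl chambers in $\mathfrak p$. For regular $H$, the chamber containing $H$ is the attracting flag of $\exp H$. Let $\pi_j$ send a chamber to its edge of type $j$. This is the projection to the quotient of $G$ by a maximal parabolic subgroup.

We use two known theorems.

**Positivity** [FG]. A Hitchin representation $\rho$ has an equivariant flag curve $\xi$ on $\partial\Gamma$. For $\gamma\ne1$, the element $\rho(\gamma)$ is loxodromic with attracting flag $\xi(\gamma^+)$. Cyclically ordered quadruples, in either orientation, map to positive quadruples. Up to the real adjoint group, a positive quadruple has the form
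$$(\mathcal F_+,\ \mathcal F_-,\ u\mathcal F_-,\ uu'\mathcal F_-).$$
Here $\mathcal F_\pm$ are the standard opposite flags, and $u,u'$ lie in Lusztig's positive unipotent semigroup fixing $\mathcal F_+$.

**Closed geodesics** [NPS]. On a closed translation surface, all but finitely many regular points lie on nonsingular closed geodesics in a dense set of directions.

The second theorem also holds on $Y^*$, if the geodesics are allowed to cross themselves. To see this, take a finite cover of $Y^*$ on which $q$ is an $h$-th power and every end has cone angle greater than $2\pi$. Such a cover exists by residual finiteness. Apply the theorem to its completion.

**Lemma 4.** *Let positive quadruples $(D_n,A_n,E_n,B_n)$ converge to $(D,A,E,B)$, where $D$ and $A$ are opposite. If $\pi_j(A)=\pi_j(B)$, then $\pi_j(E)=\pi_j(A)$.*

*Proof.* Acting by a convergent sequence in $G$, assume $(D_n,A_n)=(\mathcal F_+,\mathcal F_-)$. The stabilizer of this pair has finitely many components, and its identity component preserves the positive semigroup. After a subsequence and a fixed change of signs, we therefore have $E_n=u_n\mathcal F_-$ and $B_n=u_nu_n'\mathcal F_-$ with $u_n,u_n'$ positive.

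There is a representation of a finite cover of $G$ with a weight basis such that:

* positive unipotent elements act by unitriangular matrices with nonnegative entries;
* the line of the lowest basis vector $v$ has the same stabilizer as $\pi_j(\mathcal F_-)$.

In simply laced type, take a fundamental representation with its canonical basis [Lus, §3]. In the other types, restrict such a representation from the simply laced group of which $G$ is a folding. The positive generators of $G$ are products of positive generators of that group.

Coefficientwise, $v\le u_nv\le u_nu_n'v$, and the coefficient of $v$ is $1$ in all three vectors. The hypothesis gives $u_nu_n'v\to v$. Hence $u_nv\to v$. ∎

Write $\rho_n=\rho(X_n,q_n)$, with flag curve $\xi_n$.

**Step 1: nonsingular closed geodesics.** Let $\sigma$ be a nonsingular closed geodesic, lifted through $x\in\tilde Y$. Suppose its unit direction $w$ has $H(w)$ regular. We claim that $F_n(x)^{-1}\xi_n(\sigma^+)$ converges to the chamber containing $H(w)$.

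Let $\mathcal D$ be a small compact neighbourhood of that chamber in the flag manifold. Choose $T$ so that $\exp(T'H(w))$ maps $\mathcal D$ into its interior for all $T'\in[T,2T]$. Parametrize one period of $\sigma$ by arclength on $[0,l]$, and cut it into intervals $[s,s']$ of length between $Tt_n$ and $2Tt_n$.

By Lemma 3(c) and continuous dependence for ODEs, each $F_n(s)^{-1}F_n(s')$ is within $o(1)$ of some $\exp(T'H(w))$, uniformly over the intervals. For large $n$ they all map $\mathcal D$ into itself, and hence so does their product.

The chosen root of $q$ is single-valued along $\sigma$, and so is the nearby root of $t_n^hq_n$. The product is therefore $F_n(x)^{-1}\rho_n(\sigma)F_n(x)$. The basin of its attracting flag is dense, so that flag lies in $\mathcal D$. This proves the claim.

**Step 2: trapping.** Let $\gamma$ be nonperipheral in $Y$. Let $x$ be a nonsingular point of its axis in $\hat Y$, not lying over the finite exceptional set of [NPS]. Let $w$ be the direction of the axis at $x$. We claim that every subsequential limit $E$ of $F_n(x)^{-1}\xi_n(\gamma^+)$ is a chamber containing $H(w)$.

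Choose nonsingular closed geodesics $\sigma_1,\sigma_2$ through $x$ with directions $w_1,w_2$ on opposite sides of $w$. Take them so close to $w$ that $H(w_1)$ and $H(w_2)$ are regular and their chambers $A,B$ both contain $H(w)$.

Since $\hat Y$ is CAT(0), the lifts of $\sigma_1,\sigma_2$ and the axis of $\gamma$ meet pairwise only at $x$. Push the axis equivariantly off the added points, within neighbourhoods that avoid $\sigma_1$ and $\sigma_2$. Its forward half then lies in the sector of $\tilde S$ bounded by the forward halves of $\sigma_1$ and $\sigma_2$.

If $\gamma^+$ equals $\sigma_1^+$ or $\sigma_2^+$, Step 1 proves the claim. Otherwise $(\sigma_1^-,\sigma_1^+,\gamma^+,\sigma_2^+)$ is cyclically ordered. By Step 1, its image under $F_n(x)^{-1}\xi_n$ subconverges to $(-A,A,E,B)$. By Lemma 4, $E$ contains every common edge of $A$ and $B$. These edges span $A\cap B$, which contains $H(w)$.

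**Step 3: integration.** Let $\omega$ be a fundamental weight. Give its representation an inner product for which $\mathfrak k$ is skew and $\mathfrak p$ is symmetric. Let $v_n$ span the highest weight line of $\xi_n(\gamma^+)$, and put
$$b_n(x)=-\log|F_n(x)^{-1}v_n|.$$
This function does not depend on the choice of lift $F_n$. If $\hat v_n$ is the unit vector along $F_n^{-1}v_n$, then
$$b_n(\gamma x)-b_n(x)=\omega(\lambda(\rho_n(\gamma))),\qquad db_n=\langle (F_n^{-1}dF_n)\hat v_n,\hat v_n\rangle .$$

Integrate $t_ndb_n$ along one period of the axis, going around each singular point by a circular arc of radius $\delta$. By Lemma 3(c), the integrand is bounded, and the arcs contribute $O(\delta)$ in the limit.

On a straight part with direction $w$, Step 2 applies at all but finitely many points. At such a point, every limit of $\hat v_n$ is a highest weight vector for a chamber containing $H(w)$. So the integrand tends to $\omega(\mathbf v(w))$.

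Dominated convergence, followed by $\delta\to0$, gives $t_n\omega(\lambda(\rho_n(\gamma)))\to\omega(L_q(\gamma))$. If $\gamma$ is peripheral, integration over small circles gives the limit $0$. ∎

## 5. A uniform comparison in rank two

From now on, $G=G_2'$ or $\mathrm{SO}_0(2,3)$. Let $\omega_1(\lambda)$ be the largest logarithmic eigenvalue modulus in the standard representation, and let $\omega_2(\lambda)$ be the sum of the two largest. These forms are a basis of $\mathfrak a^*$, and $\omega_1\le\omega_2\le2\omega_1$ on $\mathfrak a^+$.

The standard Higgs bundle is the orthogonal sum $\bigoplus K^k$, with $|k|\le3$ or $|k|\le2$ respectively [EOT, OT2]. A real vector $v$ has components satisfying $|v_{-k}|=|v_k|$, and the flat quadratic form is $\sum(-1)^k|v_k|^2$. The surface $\nu$ is the real unit section of $K^0$.

In a local coordinate, let $a$ be the norm of the Higgs field component $K\to K^0$. Then $g_\nu=2a^2|dz|^2$.

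The function $a^2$ is a constant multiple of $U_s$, where $s$ indexes the short simple root. The constant is $1$. Indeed, $\Lambda$ is normal, its nonzero eigenvalues have modulus one, and its image contains $K^0$. Thus $m=U_s|dz|^2$. This metric is negatively curved ([EOT, Proposition 2.1] and [OT2]).

For $G_2'$, the component $K^3\to K^2$ has norm $a/\sqrt2$. The component $K^{-2}\to K^3$ has norm at most $a/\sqrt2$. This is the inequality $U_0\le U_s$, also proved in [EOT]. It follows from the maximum principle, since (2) gives $\partial_z\partial_{\bar z}\log(U_0/U_s)=U_0-U_s$.

**Proposition 5.** *For every Hitchin representation $\rho$ and every $\gamma\in\Gamma$,*
$$\sqrt2\,\ell_m(\gamma)\le\omega_1(\lambda(\rho(\gamma)))\le C(G)\,\ell_m(\gamma).$$

For $\mathrm{SO}_0(2,3)$ the lower bound is known [CTT]. Our proof uses a gradient inequality in the spirit of Filip [Fil]. Related bounds for other cyclic Higgs bundles appear in [BDL].

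*Proof.* The upper bound follows from (1) and Lemma 3(b).

For the lower bound, fix $x\in\tilde X$ and let $v$ be the flat section equal to $\nu(x)$ at $x$. Set $v_3=0$ in the case $\mathrm{SO}_0(2,3)$. The function $v_0(y)=\langle\nu(x),\nu(y)\rangle$ is real. Since $\langle v,v\rangle=1$,
$$P:=v_0^2-2|v_3|^2=1+2\big(|v_1|^2-|v_2|^2\big).$$
Flatness of $v$ and the bounds above give
$$|\partial_zv_0|=a|v_1|,\qquad \big|\partial_z|v_3|^2\big|\le\sqrt2\,a|v_2||v_3|.$$
Where $P>1$, we have $|v_0|>\sqrt2|v_3|$ and $|v_1|>|v_2|$. The reverse Cauchy–Schwarz inequality gives
$$|\partial_zP|\ge2a\big(|v_0||v_1|-\sqrt2|v_3||v_2|\big)\ge\sqrt2\,a\sqrt{P(P-1)}.$$
So $R=\operatorname{arccosh}\sqrt P$ satisfies $|\nabla R|_{g_\nu}\ge1$ on $\{P>1\}$.

In a coordinate centred at $x$, flatness gives $|v_1|=a(x)|z|+O(|z|^2)$ and $|v_2|=O(|z|^2)$. Hence $x$ is a nondegenerate local minimum of $P$. Let $D_\varepsilon$ be the small disc around $x$ bounded by $\{R=\varepsilon\}$.

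The flow of $\nabla R/|\nabla R|^2$ has speed at most one and increases $R$ at unit rate, so it is forward complete. The union of $D_\varepsilon$ with the forward orbits of $\partial D_\varepsilon$ is open. It is also closed, because $P$ is continuous and tends to infinity uniformly along these orbits. So it is all of $\tilde X$.

Letting $\varepsilon\to0$ gives $d_{g_\nu}(x,y)\le R(y)$. Therefore
$$|\langle\nu(x),\nu(y)\rangle|\ge\cosh d_{g_\nu}(x,y).$$
Take $y=\gamma^kx$ and let $k\to\infty$. ∎

## 6. Every limit is a mixed structure

We use the following standard facts about geodesic currents [Bon, Ota].

* The intersection form $i$ is continuous and bilinear, and weighted closed curves are dense.
* A bound on intersection with a filling system gives precompactness. Only finitely many closed curves satisfy such a bound.
* The currents with zero self-intersection are the measured laminations.
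* The geodesics sharing exactly one endpoint with a given lift of a closed geodesic form a null set.
* A negatively curved metric has a Liouville current, which computes its lengths. The product measure of the pairs of geodesics crossing in a given region is a universal constant times its area.

By [MZ], each Hitchin representation $\rho$ also has currents whose intersection functions are $\omega_k\circ\lambda\circ\rho$, for $k=1,2$. Here we use that $\lambda$ is invariant under inversion in our two groups.

We now prove Theorem A(2), passing to subsequences freely. Let $\mu_{1,n},\mu_{2,n}$ be these currents for $\rho_n$, and let $\mu_{0,n}$ be the Liouville current of $m_n$. By Proposition 5, we may assume $t_n\mu_{k,n}\to\mu_k$ for $k=0,1,2$, and
$$i(\mu_k,\cdot)\le C\,i(\mu_0,\cdot)\quad\text{on all currents}. \tag{4}$$
Continuity of self-intersection bounds $t_n^2\operatorname{Area}(m_n)$. Put $\hat q_n=t_n^hq_n$. By Lemma 3(a,b), the flat areas $\operatorname{Area}(\hat q_n)$ are bounded, and
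$$t_n^2\operatorname{Area}(g_n)-\operatorname{Area}(\hat q_n)\to0. \tag{5}$$
Fix a finite filling system of curves on $S$. By the same lemma, it has representatives of bounded $\hat q_n$-length.

### Step 1: the flat piece

By Deligne–Mumford compactness, there are a possibly disconnected surface $X_\infty$ of finite type, multicurves $\mathcal C_n$, and diffeomorphisms $\psi_n:X_\infty\to X_n\setminus\mathcal C_n$ under which the complex structures converge on compact sets.

The area bound and subharmonicity of $|\hat q_n|^{2/h}$ give local bounds on $\hat q_n$. So $\psi_n^*\hat q_n$ converges to a differential $q$ of finite area. Let $Y$ be the union of the components on which $q\not\equiv0$.

We must control the markings. Given an essential closed curve $\beta$ in $Y$, choose an immersed compact annulus in $Y^*$ foliated by curves homotopic to $\beta$. By the coarea formula, for each $n$ some leaf meets the representatives of the filling system a bounded number of times. Hence the curves $\psi_n(\beta)$ lie in finitely many homotopy classes.

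Apply this to the peripheral curves of $Y$ and to a finite filling system of $Y$. Their images determine $\psi_n|_Y$ up to finitely many isotopy classes. So we may regard $Y$ as a fixed subsurface of $S$ on which $(X_n,\hat q_n)$ converges to $q$.

### Step 2: no area is lost

A collar around a curve of $\mathcal C_n$ is a cylinder $\{0\le\operatorname{Re}s\le M_n\}/2\pi i\mathbb Z$, with $M_n\to\infty$ and with ends in a compact part of $X_\infty$. Write $\hat q_n=f_n\,ds^h$, and let $r_n$ be the constant Laurent coefficient of $f_n$. Since $f_n$ is bounded near both ends,
$$|f_n-r_n|\le C\big(e^{-\operatorname{Re}s}+e^{\operatorname{Re}s-M_n}\big).$$
Every path across the collar therefore has length at least $M_n|r_n|^{1/h}-C$. The filling system crosses the collar, so $|r_n|^{1/h}\le C/M_n$.

It follows that $\{R\le\operatorname{Re}s\le M_n-R\}$ has area at most $C/M_n+Ce^{-2R/h}$. Hence $\operatorname{Area}(\hat q_n)\to\operatorname{Area}(q)$. By (5) and Lemma 3, for every compact core $K$ of $Y$,
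$$\limsup_n t_n^2\operatorname{Area}_{m_n}(S\setminus K)\le C\operatorname{Area}_q(Y\setminus K). \tag{6}$$

### Step 3: splitting the currents

Put $N_0=|\cdot|$ and $N_k=\omega_k\circ\mathbf v$ for $k=1,2$. These are norms. For every curve $\gamma$ in $Y$, peripheral or not,
$$i(\mu_k,\gamma)=\ell_q^{N_k}(\gamma). \tag{7}$$
For $k=1,2$ this is Theorem B. For $k=0$, the lower bound is Lemma 2. The upper bound follows from Lemma 3(c), applied to the flat representative with small detours around singular points.

In particular, $i(\mu_k,\partial Y)=0$. Make $\partial Y$ geodesic in a reference hyperbolic metric. Then $\mu_k=\mu_k^Y+\tau_k$, where $\mu_k^Y$ is carried by geodesics in the open set $Y$ and $\tau_k$ by geodesics in $S\setminus Y$. We claim that
$$i(\mu_k^Y,\gamma)=\ell_q^{N_k}(\gamma)\quad\text{for all }\gamma\in\Gamma. \tag{8}$$

Let $I$ be a geodesic arc joining distinct boundary lines of $\tilde Y$. Let $c_1,c_2$ generate their stabilizers, and let $p_1,p_2$ be the corresponding added points. Let $M$ be the $\mu_k^Y$-measure of the geodesics crossing $I$. Up to a null set, these are the geodesics separating the two boundary lines. It suffices to show that $M=d_{N_k}(p_1,p_2)$.

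Put $\gamma_j=c_1^jc_2^j$. This class has a representative that runs along $I$ twice and otherwise follows $\partial Y$. So $i(\mu_k^Y,\gamma_j)\le2M$.

As $j\to\infty$, the axes of $\gamma_j$ and $c_1^{-j}\gamma_jc_1^j$ converge to the geodesics $(c_2^-,c_1^+)$ and $(c_1^-,c_2^+)$. Each of these crosses almost all the separating geodesics. Fixed compact segments of the two limits are approximated by disjoint parts of one period of $\gamma_j$. Hence $i(\mu_k^Y,\gamma_j)\to2M$.

In $\hat Y$, the element $c_i^j$ rotates about $p_i$ through an angle tending to infinity. For large $j$, the broken path $\dots,p_2,p_1,\gamma_jp_2,\gamma_jp_1,\dots$ is therefore a geodesic. So $\ell_q^{N_k}(\gamma_j)=2d_{N_k}(p_1,p_2)$. Now (7) gives $M=d_{N_k}(p_1,p_2)$, which proves (8).

### Step 4: the remainder is a lamination

We first show that $i(\tau_0,\tau_0)=0$.

Let $Z$ be a component of $S\setminus\overline Y$, and let $Z_n$ be its representative with $m_n$-geodesic boundary. Fix a compact core $K$ of $Y$. The $m_n$-geodesic representatives of $\partial Y$ have $\hat q_n$-length tending to zero. They are essential, so they miss $K$ for large $n$. Each component of $K$ contains nonperipheral curves of $Y$, so $K$ is then disjoint from $Z_n$. By (6),
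$$t_n^2\operatorname{Area}_{m_n}(Z_n)\to0.$$

Suppose $\tau_0$ has positive self-intersection in $Z$. Then two geodesics of its support cross in a lift $\tilde Z$. We can choose them so that none of their endpoints is an endpoint of a boundary line of $\tilde Z$.

The closed arcs at infinity cut off by these boundary lines have diameters tending to zero. So the four endpoints have disjoint small neighbourhoods such that no such arc meets two of them. These neighbourhoods define open boxes $B_1,B_2$ of geodesics, with $\mu_0(B_i)>0$.

An $m_n$-geodesic from $B_1$ crosses every $m_n$-geodesic from $B_2$. The crossing lies in $\tilde Z_n$, because the two geodesics cannot enter the same complementary half-plane. Since $\Gamma$ acts properly on pairs of crossing geodesics, there is $C'$ independent of $n$ with
$$t_n\mu_{0,n}(B_1)\cdot t_n\mu_{0,n}(B_2)\le C't_n^2\operatorname{Area}_{m_n}(Z_n)\to0.$$
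This contradicts $\mu_0(B_i)>0$.

Applying (4) twice gives $i(\tau_j,\tau_k)\le C^2i(\tau_0,\tau_0)=0$ for all $j,k$. So $\tau_0+\tau_1+\tau_2$ is a measured lamination. Call its support $\mathcal L$, and put $\eta_0=\tau_0$. With (8), this proves the assertion about $\ell_{m_n}$.

Write $\alpha_j=\sum_ka_{jk}\omega_k$ and put $\eta_j=\sum_ka_{jk}\tau_k$, for $j,k\in\{1,2\}$. Then (8) gives $L=L_{q,\eta}$. So far, however, $\eta_1$ and $\eta_2$ are only signed transverse measures on $\mathcal L$.

### Step 5: the measures $\eta_j$ are nonnegative

Fix $j\in\{1,2\}$. Since $L$ takes values in $\mathfrak a^+$,
$$\alpha_j(L_q(\gamma))+i(\eta_j,\gamma)\ge0\quad\text{for all }\gamma. \tag{9}$$

*Minimal components other than closed leaves.* Let $I$ be a short geodesic transversal to such a component, missing the other components and $\partial Y$. Suppose a leaf crosses $I$ at $x$ and later at $y$, in the same direction. Close up the leaf segment by $[y,x]\subset I$, and call the result a *return loop* $\gamma$.

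Along a lift of $\gamma$, the successive lifts of the leaf bound nested half-planes. Hence $\gamma$ crosses $\mathcal L$ essentially, and $i(\eta_j,\gamma)=\eta_j([x,y])$. Also $L_q(\gamma)=0$.

Suppose the negative part $\eta_j^-$ charges $I$. By differentiation of measures on the line, for $\eta_j^-$-almost every $x$ we have $\eta_j([x,y])<0$ whenever $y\ne x$ is close enough to $x$. Poincaré recurrence gives a return loop with such $x$ and $y$. This contradicts (9).

*Closed leaves.* Let $c$ be a closed leaf and let $\varepsilon>0$. On each side of $c$, we find an essential arc that leaves and returns on that side and contributes $O(\varepsilon)$ to (9).

Suppose first that the side is not in $Y$. Consider the adjacent component of $S\setminus(\mathcal L\cup\partial Y)$. If all its boundary leaves are closed, it contains an essential arc from $c$ to $c$, and this arc contributes nothing. Otherwise, go from $c$ to a nonclosed boundary leaf and follow it to a transversal of total variation less than $\varepsilon$. Traverse a return loop and come back along the same path. The arc is essential, because the return loop is not homotopic to a power of $c$.

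Suppose now that the side is in $Y$, with corresponding puncture $p$. Choose a direction $w$ with $\alpha_j(\mathbf v(w))=0$. By Poincaré recurrence, there are arbitrarily long nonsingular segments in this direction that start and end within $\varepsilon$ of $p$.

Lift a long one to $[y,y']\subset\hat Y$. Its endpoints lie within $\varepsilon$ of distinct added points $p_1,p_2$ over $p$. By Lemma 1,
$$\sum_ka_{jk}\,d_{N_k}(p_1,p_2)=\sum_ka_{jk}\,d_{N_k}(y,y')+O(\varepsilon)=O(\varepsilon).$$
So the arc determined by $p_1,p_2$ has the required property.

Join the two arcs along $c$. The resulting curve $\gamma$ has $i(\gamma,c)=2$. If $\eta_j(c)$ denotes the weight of $c$, then (9) gives $2\eta_j(c)+O(\varepsilon)\ge0$. Hence $\eta_j(c)\ge0$.

This proves Theorem A(2). ∎

## 7. Every mixed structure is a limit

The set of all limits $\lim t_n\lambda\circ\rho_n$ with $t_n\to0$ is closed under pointwise convergence. By Theorem B, it contains $L_q$ for every holomorphic differential on a closed surface. To prove Theorem A(1), it remains to approximate each nonzero $L_{q,\eta}$ by such functions.

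**Reduction to multicurves.** By [LM, Theorem C], the ergodic measures of a minimal lamination can be approximated simultaneously by weighted components of a sequence of multicurves. Apply this in the subsurface filled by each nonclosed minimal component of $\eta_1+\eta_2$.

We may therefore assume that $\eta_1,\eta_2$ are carried by one multicurve $\mathcal C\supset\partial Y$ disjoint from $Y$. Since $\mathbf v$ is onto, there are $w_c\in\mathbb C$ with
$$L_{q,\eta}=L_q+\sum_{c\in\mathcal C}i(c,\cdot)\,\mathbf v(w_c).$$

**Plumbing.** Give the other components of $S\setminus\mathcal C$ any complex structures of finite type, and extend $q$ by zero. We obtain a stable curve $X_0$ with dualizing sheaf $\mathcal K$. Finite area means that the poles of $q$ have order at most $h-1$. So $q$ is a section of $\mathcal K^h$ whose *residue*, the coefficient of $(dz/z)^h$, vanishes at every node.

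For each node $c$, there is a section $\varphi_c$ of $\mathcal K^h$ with residue $1$ at $c$ and $0$ at the other nodes. Indeed, on a component of the normalization with puncture divisor $D$, we have $H^1(K^h((h-1)D))=0$ by degree. So the residues can be prescribed freely.

Plumb every node by $zz'=\epsilon$. Since $H^1(X_0,\mathcal K^h)=0$ [DM], the sections $q$ and $\varphi_c$ extend holomorphically to this family. On the fibre $\epsilon=e^{-M}$, marked without twisting, put
$$q_M=q+\sum_c(w_c/M)^h\varphi_c .$$
As $M\to\infty$, we have $q_M\to q$ on compact subsets of $S\setminus\mathcal C$. In the neck of $c$, uniformly in $M$,
$$q_M=\big((w_c/M)^h+O(|z|+|z'|)\big)(dz/z)^h. \tag{10}$$

We claim that, for every invariant norm $N$ and every $\gamma$,
$$\ell^N_{q_M}(\gamma)\longrightarrow \ell^N_\infty(\gamma):=\ell_q^N(\gamma)+\sum_ci(c,\gamma)N(w_c). \tag{11}$$

*Upper bound.* We have $|N(u^{1/h})-N(u'^{1/h})|\le C|u-u'|^{1/h}$ for $u,u'\in\mathbb C$. By (10), a radial segment across the subneck $\{|z|,|z'|\le\delta\}$ has $N$-length
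$$N(w_c)+O(\delta^{1/h})+o(1).$$
The boundary circles of the subneck have length $O(\delta^{1/h})+o(1)$.

Represent $\gamma$ by such radial segments, its truncated flat representative in $Y$, fixed arcs in the other components, and boundedly many turns around those circles. Lemma 1, followed by $\delta\to0$, gives $\limsup\ell^N_{q_M}(\gamma)\le\ell^N_\infty(\gamma)$.

*The Euclidean norm.* Take $K$ from Lemma 2, and take $\delta$ so small that the subnecks miss $K$. Every representative of $\gamma$ crosses the subneck of $c$ at least $i(c,\gamma)$ times. By (10), each crossing has length at least $|w_c|-O(\delta^{1/h})-o(1)$. Adding the length inside $K$ proves (11) for $N=|\cdot|$.

*General norms.* Put $N_\theta(w)=N(e^{i\theta}w)$ and
$$E_M(\theta)=\ell^{N_\theta}_{q_M}(\gamma)-\ell^{N_\theta}_\infty(\gamma).$$
The Euclidean lengths are bounded, so the functions $E_M$ are uniformly bounded and uniformly Lipschitz. Every subsequential limit is nonpositive, by the upper bound.

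The average of $N_\theta$ over $\theta$ is a multiple of the Euclidean norm, so every such limit also has mean zero. It therefore vanishes identically. This proves (11).

Taking $N=N_1,N_2$ gives $L_{q_M}\to L_{q,\eta}$. This completes the proof of Theorem A. ∎

**Recovering the theorem of [EOT].** By Proposition 5, the induced metrics and the Jordan projections diverge at the same scale. So Theorem A(2) shows that every projective limit of induced metrics along a divergent sequence is a scalar mixed structure. Conversely, Lemmas 2 and 3(c) show that each $\ell_q$ on a closed surface is a limit along a ray. By (11) with $N=|\cdot|$, these functions are dense among scalar mixed structures.

**The phase of $q$ is detected.** Let $q\ne0$ on a closed surface, and suppose $L_{e^{i\theta}q}=sL_q$ with $s>0$. Evaluate on nonsingular closed geodesics, whose directions are dense. We get $\mathbf v(e^{i\theta/h}w)=s\,\mathbf v(w)$ for all $w$. Euclidean norms give $s=1$. The first coordinate, $2\max_{\zeta^h=1}\operatorname{Re}(\zeta w)$, then forces $e^{i\theta}=1$.
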